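\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{obs}{Observation}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\nc}{{\rm NTC}}
\newcommand{\ctc}{{\rm CTC}}
\newcommand{\va}{{\rm VA}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Total Curvature and the Topology of Soap Films]
{Total Curvature and the Topology of Soap Films Spanning Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a finite graph in $\R^n$ whose net total curvature is at
most $4\pi-\delta$. We prove that every soap film spanning $\Gamma$ is a
neighborhood retract, with Betti numbers bounded in terms of $n$, $\delta$
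and the number of edges only. A soap film here is any strongly stationary
integral varifold whose support contains $\Gamma$. It may be singular and
unstable, and the edges of $\Gamma$ need not be smooth. In particular, the
genus of a minimal surface bounded by a Jordan curve of total curvature less
than $4\pi$ is bounded in terms of that total curvature and $n$, whatever
the shape of the curve. The constant $4\pi$ is sharp. For graphs in $\R^3$
without free ends we also show that the film is unknotted: its exterior is a
disjoint union of handlebodies.
\end{abstract}

\maketitle

\section{INTRODUCTION: TOPOLOGY OF A SOAP FILM}\label{intro}

A knotted curve in $\R^3$ has total curvature greater than $4\pi$, by the
theorem of F\'ary \cite{Fa} and Milnor \cite{Mi}. The same constant governs
the minimal surfaces which a Jordan curve can bound. Nitsche \cite{N} proved
that an analytic curve in $\R^3$ of total curvature at most $4\pi$ bounds
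only one minimal disk. Meeks and Yau \cite{MY} excluded all other minimal
surfaces when the curve also lies on the boundary of a convex body. Without
that extra hypothesis, Ekholm, White and Wienholtz \cite{EWW} proved that
every minimal surface spanning the curve is embedded, and they found examples
which are M\"obius strips. Above $4\pi$ the topology is unrestricted. Almgren
and Thurston \cite{AT} and Hubbard \cite{Hu} constructed curves of total
curvature arbitrarily close to $4\pi$ which bound minimal surfaces of
arbitrarily large genus.

This leaves the question of how much topology can occur below $4\pi$. It was
conjectured in \cite{EWW} that only disks and M\"obius strips occur. The
orientable case is known as the $4\pi$-conjecture of Meeks, Yau and Nitsche
(see \cite{MP}). White \cite{W} showed that only disks occur in $\R^3$ below
$3\pi$, and obtained a slightly larger constant for orientable surfaces. In
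the whole range below $4\pi$, the closest result to ours is that of Tinaglia
\cite{Ti}. He bounded the genus of orientable minimal surfaces in $\R^3$ in
terms of the total curvature, the length, the $C^{2,\alpha}$ norm and the
tubular radius of the curve. Total curvature controls none of the last three
quantities. It allows a curve to have corners, to come close to itself, and
to run alongside itself, at any number of different scales.

The question is equally natural when the wire is a {\em graph} $\Gamma$, in
which case the films are usually singular. Gulliver and Yamada bounded the
density of such a film by the cone total curvature $\ctc(\Gamma)$ in
\cite{GY1}. In \cite{GY2} they introduced the net total curvature
$\nc(\Gamma)$ and showed that it controls the topology of the wire: a graph
with $\nc<\infty$ is tame, and a theta graph with $\nc<4\pi$ is unknotted.
For the topology of the film, no bound seems to be known. The regularity
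theorems of Taylor \cite{Ta} in the interior, and the work of David \cite{Da}
and of De Lellis and Glaudo \cite{DG} along a smooth wire, are local, and
they concern films with a minimizing property.

We shall prove that below $4\pi$, total curvature controls the topology of
the film as well. Let $\Gamma\subset\R^n$ have $m$ edges, and suppose that
$\nc(\Gamma)$ or $\ctc(\Gamma)$ is at most $4\pi-\delta$. Then the support
$S$ of any soap film spanning $\Gamma$ is a deformation retract of a compact
manifold neighborhood, and its Betti numbers satisfy
$$\sum_i b_i(S)\ \leq\ C(n,\delta,m)$$
(Theorem~\ref{main} and Corollary~\ref{ntccor}). The number of tetrahedral
points obeys the same kind of bound. For a Jordan curve this is a genus bound
which is independent of the shape of the curve, in any codimension, for
orientable and nonorientable surfaces (Corollary~\ref{genus}). It follows
that the least total curvature needed to bound a minimal surface of genus $g$
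tends to $4\pi$ as $g\to\infty$ (Corollary~\ref{limit}). In this sense the
$4\pi$-conjecture is asymptotically correct. We do not decide the conjecture
itself. Our constants come from compactness arguments, and we have no control
of them as $\delta\to0$.

Under these hypotheses there is no curvature estimate for the film, and no
local description of it at the wire. We therefore work in the
{\em complement} of $S$, and count critical points of the distance function
from $S$. A star-shaped set has no such critical points. As seen from any
point, the film is nearly a cone at all but a bounded number of scales. Away
from the vertex of that cone, the density of the film plus one half for each
strand of wire is a half-integer less than $2$, hence at most $\frac32$. We
show that all further blow-ups at such a point are star-shaped. As a result,
the critical points lie in a bounded number of balls, each of radius
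comparable to its distance from $S$.

Several ingredients have a history. Critical points of distance functions
were introduced by Grove and Shiohama \cite{GS}, and were used to bound Betti
numbers by Gromov \cite{G1}; for subsets of $\R^n$ see \cite{CCL}. Counting
the non-conical scales is a familiar route to finiteness and regularity
theorems \cite{AC}, \cite{CN}, \cite{E}. The monotonicity formula is that of
\cite{G2} and \cite{EWW}. Parity arguments like the one in
Proposition~\ref{star} appear in \cite{S2} and \cite{Ti}.

In section~\ref{defs} we compare total curvature with the visual angle of a
graph, which is the quantity our proof uses. Section~\ref{monot} treats the
monotonicity formula and limits of films. In section~\ref{lines} we study
films bounded by parallel lines, and in section~\ref{crit} we locate the
critical points. Section~\ref{bounds} contains the main theorem and its
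corollaries. Finally, in section~\ref{FM} we combine it with Milnor's height
functions to prove a F\'ary--Milnor theorem for soap films
(Theorem~\ref{unknot}).

\section{DEFINITIONS OF VISUAL ANGLE AND OF SOAP FILMS}\label{defs}

Throughout, $n\geq3$, and $B_r(p)$ is an open ball in $\R^n$. A {\em graph}
is finite, embedded in $\R^n$, and has no isolated vertices. Its edges are
continuous curves.

\subsection{Total curvature and visual angle}

The total curvature $\cC(\gamma)$ of a curve is the supremum, over inscribed
polygons, of the sum of the exterior angles \cite{Mi}. If it is finite, then
$\gamma$ is rectifiable, and $\cC(\gamma)$ is the total variation of the unit
tangent vector, measured in the sphere (see \cite{Su}). We call $\gamma$
{\em $\eps$-straight} if $\cC(\gamma)\leq\eps$. Its tangent vector then stays
within $\eps$ of a fixed unit vector. For a graph we put
$$\Lambda(\Gamma):=\sum_{{\rm edges}\ E}\big(1+\cC(E)\big),$$
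and we always assume that this is finite. Let $0<\eps\leq\frac12$. By cutting
each edge whenever the curvature accumulated since the last cut reaches
$\eps$, we may divide $\Gamma$ into at most $\Lambda(\Gamma)/\eps$ arcs which
are $\eps$-straight.

Along a rectifiable curve, $X^\perp$ will denote the component of a vector
$X$ normal to the curve.

\begin{defi}
For $p\in\R^n$, let $\omega_p$ be the measure on $\Gamma$ given by
$$d\omega_p=\frac{|(x-p)^\perp|}{|x-p|^2}\,ds.$$
The {\em visual angle} of $\,\Gamma$ is
$\va(\Gamma):=\sup_{p}\omega_p(\Gamma)$.
\end{defi}

Thus $\omega_p(\Gamma)$ is the length of the radial projection of $\Gamma$ to
the unit sphere about $p$. By Fatou's lemma, the supremum is unchanged if it
is restricted to $p\notin\Gamma$.

We recall the two notions of total curvature of Gulliver and Yamada. Let $P$
be a polygonal graph and $e\in S^{n-1}$. Write $d^-(e,q)$ and $d^+(e,q)$ for
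the numbers of segments which leave a vertex $q$ downward and upward, with
respect to the height $\langle e,\cdot\rangle$, and set
\begin{equation}\label{mu}
\mu(e):=\sum_q\tfrac12\big[d^-(e,q)-d^+(e,q)\big]^+ .
\end{equation}
Then $\nc(P)$ is $2\pi$ times the mean of $\mu$ over $S^{n-1}$. The {\em net
total curvature} $\nc(\Gamma)$ is the supremum of $\nc(P)$ over the polygonal
graphs obtained by inscribing a polygon in each edge \cite{GY2}. For a Jordan
curve it equals $\cC(\Gamma)$. If $\Gamma$ is piecewise $C^2$, with unit
tangent vectors $T_i(q)$ pointing into the edges at each vertex $q$, its
{\em cone total curvature} \cite{GY1} is
$$\ctc(\Gamma):=\sum_E\cC(E)+\sum_q\ \max_{u\in S^{n-1}}\sum_i
\Big(\frac\pi2-\angle\big(T_i(q),u\big)\Big).$$

\begin{lem}\label{visual}
{\rm(a)} For any arc $\gamma$ and any point $p$,
$\omega_p(\gamma)\leq\pi+\cC(\gamma)$.

{\rm(b)} If $\,\Gamma$ has $m$ edges, then $\va(\Gamma)\leq\nc(\Gamma)$ and
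$\Lambda(\Gamma)\leq m+\nc(\Gamma)$. For piecewise $C^2$ graphs, both
inequalities also hold with $\ctc$ in place of $\nc$.
\end{lem}

\begin{proof}
For (a) and for $\va\leq\nc$, we may assume that $p$ is not on the curve or
graph. By lower semicontinuity of length, we may also assume that the curve
or graph is polygonal. By Crofton's formula, the length of the radial
projection is $\pi$ times the mean number of points in the hyperplane
$\langle e,x-p\rangle=0$. On an arc, this number is at most one more than the
number of interior local extrema of the height. The mean of the latter is
$\cC(\gamma)/\pi$, which proves (a). On a graph, the number of points in the
hyperplane equals the sum of $d^--d^+$ over the vertices above it, which is
at most $2\mu(e)$. Thus $\va\leq\nc$.

The inequality $\va\leq\ctc$ is the Gauss--Bonnet estimate for cones proved
in \cite{GY1}. The bounds on $\Lambda$ hold because the vertices of $\Gamma$
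contribute nonnegative terms to $\nc$ and to $\ctc$.
\end{proof}

\subsection{Soap films}

We refer to \cite{A} and \cite{S1} for varifolds. All our varifolds $V$ are
two-dimensional and integral. The weight measure is $\|V\|$, and the density
at $p$ is $\theta(V,p)$.

When we pass to limits, different arcs of a graph may merge. By a {\em wire}
we therefore mean a finite list of rectifiable arcs, rays or lines, with
repetitions allowed. An integral over a wire, and likewise $\omega_p$, is the
sum over the list. Following \cite[\S7]{EWW}, we call $V$ {\em strongly
stationary} with respect to a wire $\Gamma$ if
\begin{equation}\label{ss}
\int\dv_VX\,d\|V\|\ \leq\ \int_\Gamma|X^\perp|\,ds
\end{equation}
for all compactly supported $C^1$ vector fields $X$. By the Hahn--Banach
theorem, it is equivalent that the left side equal
$\int_\Gamma\langle X,\nu\rangle\,ds$ for some measurable normal field $\nu$
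with $|\nu|\leq1$.

\begin{defi}\label{film}
A {\em soap film spanning} a graph $\Gamma$ is an integral varifold $V$,
strongly stationary with respect to $\Gamma$, whose support $S$ is compact
and contains $\Gamma$.
\end{defi}

Every compact branched minimal surface bounded by a smooth Jordan curve is a
soap film, by the first variation formula. So is every area-minimizing
integral current, or flat chain modulo $k$, bounded by a rectifiable Jordan
curve. Indeed, one may compare it with its image under the flow of $-X$,
together with the ribbon swept out by the curve. The definition allows triple
curves, tetrahedral points and several sheets along the wire.

\section{MONOTONICITY FORMULA AND LIMITS OF FILMS}\label{monot}

Let $V$ be strongly stationary with respect to a wire $\Gamma$, with
$\omega_p(\Gamma)<\infty$. Define
$$\Theta(p,r):=\frac{\|V\|(B_r(p))}{\pi r^2}+\frac1{2\pi}\int_{B_r(p)}
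\Big(1-\frac{|x-p|^2}{r^2}\Big)\,d\omega_p .$$
This is the area ratio of $V$ together with the exterior cone over $\Gamma$,
as in \cite{EWW}. We include the proof of its monotonicity, since we shall
need the case of equality. Write $X^N$ for the component of $X$ normal to the
tangent plane of $V$.

\begin{lem}\label{mono}
Take $p=0$. Let $0<r<R$ and
$\varphi(x):=\big[\max(|x|,r)^{-2}-R^{-2}\big]^+$. Then
$$\Theta(0,R)-\Theta(0,r)=
\frac1\pi\int_{B_R\setminus B_r}\frac{|x^N|^2}{|x|^4}\,d\|V\|+
\frac1{2\pi}\int_\Gamma\varphi\,\big(|x^\perp|-\langle x,\nu\rangle\big)\,ds.$$
Both integrands are nonnegative.
\end{lem}

\begin{proof}
The tangential divergence of $X=\varphi x$ is $2r^{-2}-2R^{-2}$ in $B_r$, and
$2|x^N|^2|x|^{-4}-2R^{-2}$ in $B_R\setminus B_r$. After the usual smoothing
of $\varphi$ we obtain
$$\frac{2\|V\|(B_r)}{r^2}-\frac{2\|V\|(B_R)}{R^2}+
2\int_{B_R\setminus B_r}\frac{|x^N|^2}{|x|^4}\,d\|V\|
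=\int_\Gamma\varphi\,\langle x,\nu\rangle\,ds.$$
On the other hand,
$$\int_\Gamma\varphi\,|x^\perp|\,ds=
\int_{B_R}\Big(1-\frac{|x|^2}{R^2}\Big)d\omega_0-
\int_{B_r}\Big(1-\frac{|x|^2}{r^2}\Big)d\omega_0 .$$
Subtract the first identity from the second and divide by $2\pi$.
\end{proof}

\begin{lem}\label{apriori}
Let $V$ be a soap film spanning a graph with $\va(\Gamma)\leq4\pi-\delta$.
Then for all $p\in\R^n$ and $r>0$,
\begin{gather}
\Theta(p,r)\leq2-\frac{\delta}{2\pi},\label{upper}\\
\int\frac{|(x-p)^N|^2}{|x-p|^4}\,d\|V\|\leq2\pi,\label{energy}\\
{\rm length}\big(\Gamma\cap B_r(p)\big)\leq c(n)\,r.\label{length}
\end{gather}
Suppose that $\Gamma$ is divided into $\eps$-straight arcs, that $p\in S$,
and that $j$ of the arcs meet $\overline B_r(p)$. Then
\begin{equation}\label{lower}
\frac{\|V\|(\overline B_r(p))}{\pi r^2}+j\,\frac{\pi+\eps}{2\pi}\ \geq\ 1 .
\end{equation}
\end{lem}

\begin{proof}
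As $R\to\infty$, $\Theta(p,R)\to\omega_p(\Gamma)/2\pi$. Thus \eqref{upper}
and \eqref{energy} follow from Lemma~\ref{mono}. For $x\in\Gamma\cap B_r(p)$,
the integral of $|(x-q)^\perp|/|x-q|^2$ over $q\in B_{2r}(p)$ is at least a
positive constant times $r^{n-1}$. Integrating $\omega_q(\Gamma)\leq4\pi$
over these $q$ gives \eqref{length}.

At $q\in S\setminus\Gamma$ we have $\Theta(q,r)\geq\theta(V,q)\geq1$. Such
points are dense in $S$, since $\|V\|(\Gamma)=0$. Letting $q\to p$ and using
Lemma~\ref{visual}(a), we obtain \eqref{lower}.
\end{proof}

For a wire made of lines and rays, let $m(p)$ be the number of its members
which contain $p$.

\begin{lem}\label{limits}
Let $G$ be $\R^n$ or $\R^n\setminus\{0\}$. Let $V_i$ be strongly stationary
with respect to a wire $\Gamma_i$ made of $\eps_i$-straight curves, where
$\eps_i\to0$, and put $S_i=\spt V_i\cup\Gamma_i$. Assume that
$\|V_i\|(B_r(p))\leq2\pi r^2$ for all balls, and that \eqref{lower} holds for
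$V_i$, with $\eps=\eps_i$, at all $p\in S_i$. Assume also that $k$ of the
curves converge to lines or rays having no endpoint in $G$, while the union
of the others eventually misses each compact subset of $G$.

Then a subsequence of $V_i$ converges in $G$ to an integral varifold $W$,
strongly stationary in $G$ with respect to the limit wire $\Gamma_\infty$.
The sets $S_i$ converge to $S_\infty=\spt W\cup\Gamma_\infty$ locally in $G$,
in the Hausdorff sense. For $p\in S_\infty\cap G$ and all small $r$,
$$\frac{\|W\|(\overline B_r(p))}{\pi r^2}+\frac{m(p)}2\ \geq\ 1 .$$
\end{lem}

\begin{proof}
The masses and first variations are locally bounded in $G$, so Allard's
compactness theorem gives an integral limit. Since $\eps_i\to0$, the tangent
vectors of the $k$ curves converge uniformly, and \eqref{ss} passes to the
limit. Away from $\Gamma_\infty$ the supports converge, by \eqref{lower} with
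$j=0$. Points of $\Gamma_\infty$ are limits of points of $\Gamma_i\subset S_i$.
Finally, choose $p_i\in S_i$ with $p_i\to p$. If $r$ is small and $i$ is
large, at most $m(p)$ curves meet $\overline B_r(p_i)$. Now take the upper
limit in \eqref{lower}.
\end{proof}

\begin{lem}\label{radial}
Let $W$ be strongly stationary in $G$ with respect to a wire $\Gamma$, and
suppose that $x^N=0$ almost everywhere on $W$.

{\rm(a)} If $\,\Gamma$ consists of lines through $0$ and rays from $0$, then
$W$ is a cone. At each $q\neq0$, every tangent cone to $W$ is a finite sum of
half-planes with edge $\R q$. In particular $2\theta(W,q)$ is an integer.

{\rm(b)} If $G=\R^n$, if $\,\Gamma$ consists of lines, and if
$\langle x,\nu\rangle=|x^\perp|$ almost everywhere on $\Gamma$, then
$\spt W\cup\Gamma$ is star-shaped about $0$.
\end{lem}

\begin{proof}
In both cases $\langle x,\nu\rangle=|x^\perp|$, since in case (a) both sides
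vanish. Given $\psi\in C^1_c(G)$, put $\psi_t(x)=\psi(tx)$. Since $x$ is
tangent to $W$, we have
$\dv_W(\psi_tx)=2\psi_t+\langle x,\nabla\psi_t\rangle$. Therefore
\begin{equation}\label{dilate}
\frac d{dt}\Big(t^2\int\psi_t\,d\|W\|\Big)=t\int_\Gamma\psi_t\,|x^\perp|\,ds .
\end{equation}

(a) The right side vanishes, so $W$ is invariant under dilations. Near
$q\neq0$ the wire consists of $m(q)$ copies of the line $\R q$. By
Lemma~\ref{mono} and what we have just shown, every blow-up of $W$ at $q$ is
an integral cone. Dilations about $0$ become translations along $\R q$ in the
limit. So the blow-up is the product of $\R q$ with a one-dimensional integral
cone, and the latter is a finite sum of rays.

(b) Let $z$ lie in $\spt W$, or on a line of $\Gamma$ which misses $0$. Take
$\psi\geq0$ with $\psi(z)>0$. Integrating \eqref{dilate} from $1$ to $t>1$
gives $\int\psi_t\,d\|W\|>0$. As the support of $\psi$ may be arbitrarily
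small, $z/t\in\spt W$. The lines through $0$ are themselves star-shaped.
\end{proof}

\section{ON FILMS BOUNDED BY PARALLEL LINES}\label{lines}

Let $W$ be strongly stationary in $\R^n$ with respect to a wire of $k\geq0$
parallel lines. A line has visual angle $\pi$ from a point off it, and $0$
from a point on it. By Lemma~\ref{mono}, as $r$ goes from $0$ to $\infty$,
the function $\Theta(p,r)+m(p)/2$ is nondecreasing, with limits
$$\vartheta(p):=\theta(W,p)+\frac{m(p)}2\qquad\mbox{and}\qquad
\vartheta_\infty:=\lim_{r\to\infty}\frac{\|W\|(B_r(p))}{\pi r^2}+\frac k2 .$$
The number $\vartheta_\infty$ does not depend on $p$.

\begin{defi}
Let $Z$ be the union of $\spt W$ and the lines. We call $W$, together with
its lines, a {\em model} if $Z$ is nonempty, $\vartheta\geq1$ on $Z$, and
$\vartheta_\infty\leq\frac32$. A model is {\em conical} if $W$ is a cone
about $0$ and all its lines pass through $0$.
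\end{defi}

A model satisfies \eqref{lower} with $\eps=0$. By Lemmas~\ref{mono},
\ref{limits} and \ref{radial}(a), its tangent cones at a point $p\in Z$ and
at infinity are conical models. Their values of $\vartheta_\infty$ are
$\vartheta(p)$ and $\vartheta_\infty$, respectively. If
$\vartheta(p)=\vartheta_\infty$, then $\Theta(p,\cdot)$ is constant, and both
integrands in Lemma~\ref{mono} vanish. Thus, by Lemma~\ref{radial}(b),
\begin{equation}\label{equal}
\vartheta(p)=\vartheta_\infty\quad\Longrightarrow\quad
Z\mbox{ is star-shaped about }p.
\end{equation}

\begin{lem}\label{conical}
In a conical model, $W$ is a sum of $2\vartheta_\infty-k$ distinct
half-planes with a common edge. If $k\geq1$, this edge is the line $\ell$
which carries the wire. In particular, $\vartheta_\infty\in\{1,\frac32\}$.
\end{lem}

\begin{proof}
Let $q\neq0$ be a point of $\spt W$ off the wire. By Lemma~\ref{radial}(a), a
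tangent cone at $q$ is a stationary sum of half-planes. There are at most
three of them, since $\vartheta(q)\leq\frac32$. So it is either a plane of
multiplicity one, or a cone $Y$ of three half-planes meeting at angles
$2\pi/3$.

Suppose $Y$ occurs at some $q$. Then $\vartheta(q)=\vartheta_\infty=\frac32$.
If $k=0$, Lemmas~\ref{mono} and \ref{radial}(a) show that $W$ is also a cone
about $q$. Hence it coincides with its tangent cone there, and we are done.
If $k\geq1$, then by \eqref{equal} $Z$ contains all segments from $q$ to
$\ell$. Being a cone about $0$, it contains the whole half-plane through $q$
with edge $\ell$. Then the tangent cone $Y$ at $q$ contains a plane, which is
false.

In the remaining case, Allard's regularity theorem shows that $W$ is smooth,
with multiplicity one, away from $0$ and the wire. Its intersection with the
unit sphere, minus the wire, is a disjoint union of geodesics of finite total
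length. Each of them is a great circle missing the wire, or a semicircle with
both ends on $\ell$. If all are semicircles, or if there are none, we are
done. If there is a great circle, then $\vartheta_\infty\leq\frac32$ implies
that $k\leq1$ and that $W$ is a single plane. For $k=0$ this is a sum of two
half-planes. For $k=1$ the plane does not contain $\ell$, so that
$\vartheta=\frac12$ on $\ell\setminus\{0\}$. This is excluded by the
definition of a model.
\end{proof}

\begin{pro}\label{star}
For every model, the set $Z$ is star-shaped about one of its points.
\end{pro}

\begin{proof}
By Lemma~\ref{conical}, $\vartheta_\infty$ and all values of $\vartheta$ on
$Z$ belong to $\{1,\frac32\}$. In view of \eqref{equal}, we need only exclude
the case that $\vartheta_\infty=\frac32$ while $\vartheta\equiv1$ on $Z$.

In that case $W$ has density one off the wire, so it is a smooth embedded
surface $M$ there. Fix a tangent cone at infinity. It consists of $3-k$
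half-planes. Let $v$ be the direction of the lines or, if $k=0$, of the edge
of this cone. By Sard's theorem, there is a hyperplane $H$ orthogonal to $v$
and transverse to $M$. Let $p_1,\dots,p_a$ be the distinct points in which
$H$ meets the wire, so that $\sum_jm(p_j)=k$. Then $H\cap M$ is a properly
embedded $1$-manifold in $H\setminus\{p_1,\dots,p_a\}$.

A tangent cone at $p_j$ consists of $2-m(p_j)$ half-planes, with edge
parallel to $v$. All these cones have multiplicity one. By Allard's theorem,
the rescalings of $M$ converge to them smoothly away from their edges. Hence
some small sphere in $H$ about $p_j$ meets $H\cap M$ transversely in exactly
$2-m(p_j)$ points. Likewise, some large sphere in $H$ meets $H\cap M$
transversely in exactly $3-k$ points. The part of $H\cap M$ between these
spheres is a compact $1$-manifold, and the number of its boundary points is
$$3-k+\sum_{j=1}^a\big(2-m(p_j)\big)=3-2k+2a .$$
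This number is odd, which is impossible.
\end{proof}

\section{CRITICAL POINTS OF THE DISTANCE FUNCTION}\label{crit}

\subsection{Scales without critical points}

\begin{defi}
Let $S\subset\R^n$ be closed and nonempty, and put $d=\dist(\cdot,S)$. For
$\eps\geq0$, a point $y\notin S$ is {\em $\eps$-critical} if for every unit
vector $u$ there is $x\in S$ with
$$|y-x|\leq(1+\eps)\,d(y)\qquad\mbox{and}\qquad
\langle u,y-x\rangle\leq\eps\,d(y).$$
\end{defi}

For $\eps=0$ these are the critical points of Grove and Shiohama.

\begin{lem}\label{nocrit}
Let closed sets $S_i$ converge locally in the Hausdorff sense to a nonempty
closed set $Z\subset\R^n$. Let $y_i$ be $\eps_i$-critical for $S_i$, where
$\eps_i\to0$ and $y_i\to y\notin Z$. Then $Z$ is not star-shaped.
\end{lem}

\begin{proof}
Passing to the limit in the definition, we see that $y$ is $0$-critical for
$Z$. Suppose $Z$ is star-shaped about $p$, and let $x\in Z$ be any nearest
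point to $y$. The segment from $x$ to $p$ lies in $Z$, so
$\langle x-p,y-x\rangle\geq0$. Therefore
$\langle y-p,y-x\rangle\geq|y-x|^2>0$. Thus the definition fails for
$u=(y-p)/|y-p|$.
\end{proof}

\begin{defi}
Let $V$ be a soap film spanning $\Gamma$, and let $\Gamma$ be divided into
$\eps$-straight arcs. A radius $r>0$ is {\em $\eps$-conical at} $p\in\R^n$ if
\begin{itemize}
\item[(i)] for each arc, the distances from $p$ to the arc and to its two
endpoints all lie outside the interval $[\eps r,r/\eps]$; and
\item[(ii)] $\displaystyle\int_{\eps r<|x-p|<r/\eps}
\frac{|(x-p)^N|^2}{|x-p|^4}\,d\|V\|\leq\eps$.
\end{itemize}
\end{defi}

The next proposition is the main step. It applies to critical points which
are arbitrarily close to the film or to the wire, compared with $r$.

\begin{pro}\label{key}
For each $\delta>0$ there is $\eps=\eps(n,\delta)\in(0,\frac12]$ with the
following property. Let $\va(\Gamma)\leq4\pi-\delta$, let $\Gamma$ be divided
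into $\eps$-straight arcs, and let $V$ be a soap film spanning $\Gamma$, with
support $S$. If $r$ is $\eps$-conical at $p$, then the sphere $|y-p|=r$
contains
\begin{itemize}
\item[(a)] no $\eps$-critical point $y$ with $d(y)\leq11\,r$, and
\item[(b)] no point $y\in S\setminus\Gamma$ with $\theta(V,y)\geq\frac74$.
\end{itemize}
\end{pro}

\begin{proof}
Otherwise there are counterexamples $V_i$, $\Gamma_i$, $S_i$, $y_i$ with
$\eps_i\to0$. We normalize so that $p=0$ and $r=1$, and pass to subsequences
as needed. Put $s_i=\dist(y_i,S_i)\leq11$. We may assume that $y_i\to y$ and
$s_i\to s$.

{\bf (1)} {\em The limit is a cone.} By (i), each arc of $\Gamma_i$ either
misses $B_{1/\eps_i}$ or meets $B_{\eps_i}$. An arc with both endpoints in
$B_{\eps_i}$ lies in $B_{3\eps_i}$. Every other arc meeting $B_{\eps_i}$ has
an endpoint outside $B_{1/\eps_i}$, so the number of such arcs is bounded, by
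\eqref{length}. They converge to lines through $0$ or to rays from $0$.

Lemma~\ref{limits} applies with $G=\R^n\setminus\{0\}$, and gives a limit
$W$. By (ii), $x^N=0$ almost everywhere on $W$. So $W$ is a cone, by
Lemma~\ref{radial}(a). We may assume that $S_i$ converges locally in $\R^n$
to a closed set $Z$, which is nonempty because $s_i\leq11$. Since
$Z\setminus\{0\}$ is invariant under dilations, $Z$ is star-shaped about $0$.

If $s>0$, we are in case (a), and Lemma~\ref{nocrit} is contradicted. Hence
$s=0$.

{\bf (2)} {\em The density near $y$ is at most $\frac32$ in the limit.} Let
$m$ be the number of limit lines and rays through $y$, and put
$\vartheta=\theta(W,y)+m/2$. By Lemma~\ref{radial}(a), $2\vartheta$ is an
integer. Fix a small $t>0$. For $q$ near $y$ and off the limit wire,
\eqref{upper} passes to the limit, and gives $\Theta_W(q,t)\leq2-\delta/2\pi$.
As $q\to y$, the measure $\omega_q$ on each of the $m$ lines and rays
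concentrates at $y$, with mass $\pi$. Therefore
$$\vartheta\ \leq\ \frac{\|W\|(B_t(y))}{\pi t^2}+\frac m2\ \leq\
2-\frac\delta{2\pi}.$$
It follows that $\vartheta\leq\frac32$.

Now consider any sequences $q_i\to y$ and $t_i\to0$. For fixed small $t$ and
large $i$, at most $m$ arcs of $\Gamma_i$ meet $B_t(q_i)$. By
Lemmas~\ref{mono} and \ref{visual}(a),
$$\limsup_{i\to\infty}\Theta_{V_i}(q_i,t_i)\leq
\limsup_{i\to\infty}\Theta_{V_i}(q_i,t)\leq
\frac{\|W\|(\overline B_t(y))}{\pi t^2}+\frac m2 .$$
Letting $t\to0$, we find
\begin{equation}\label{threehalves}
\limsup_{i\to\infty}\Theta_{V_i}(q_i,t_i)\leq\frac32 .
\end{equation}
With $q_i=y_i$, this excludes case (b). So we are in case (a), and $s_i>0$.

{\bf (3)} {\em The second blow-up is a model.} Rescale by
$x\mapsto(x-y_i)/s_i$. The endpoints of all arcs go to infinity. The arcs
which stay at bounded distance are among the $m$ arcs above, so they converge
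to lines parallel to $y$. Lemma~\ref{limits}, now with $G=\R^n$, gives a
limit $W'$ and a limit set $Z'$, with $\dist(0,Z')=1$. It also shows that
$\theta(W',\cdot)+m(\cdot)/2\geq1$ on $Z'$. For $q$ off the lines and any
$R>0$, \eqref{threehalves} gives
$$\Theta_{W'}(q,R)\leq\liminf_{i\to\infty}\Theta_{V_i}(y_i+s_iq,\,s_iR)
\leq\frac32 .$$
Thus $W'$ is a model, and $Z'$ is star-shaped by Proposition~\ref{star}. But
$0$ is $\eps_i$-critical for the rescaled sets. This contradicts
Lemma~\ref{nocrit}.
\end{proof}

\subsection{Counting the critical points}

By a {\em dyadic interval} we mean an interval $[2^j,2^{j+1})$, where $j$ is
an integer.

\begin{lem}\label{dyadic}
Let $Y\subset\R^n$ be finite. Suppose that for each $p\in Y$, the distances
from $p$ to the other points of $Y$ lie in at most $J$ dyadic intervals. Then
$Y$ has at most $c^J$ points, where $c=c(n)$.
\end{lem}

\begin{proof}
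Choose $c$ so that any set of diameter $D$ is the union of $c$ subsets of
diameter at most $D/8$. We use induction on $J$; the case $J=0$ is clear. Let
$Y$ have diameter $D>0$, and let $Y'$ be one of these subsets. Each $p\in Y'$
has distance at least $D/2$ from some point of $Y$. The dyadic interval
containing that distance contains no number $\leq D/8$. So $Y'$ satisfies the
hypothesis with $J-1$ in place of $J$.
\end{proof}

\begin{pro}\label{cover}
Let $\va(\Gamma)\leq4\pi-\delta$ and $\Lambda(\Gamma)\leq\Lambda$, and let
$\eps$ be as in Proposition~\ref{key}. There is $N=N(n,\delta,\Lambda)$ such
that, for any soap film spanning $\Gamma$, the $\eps$-critical points of its
support $S$ are covered by at most $N$ balls of the form $B_{d(y)/10}(y)$.
Moreover, at most $N$ points of $S\setminus\Gamma$ have density
$\geq\frac74$.
\end{pro}

\begin{proof}
Divide $\Gamma$ into at most $\Lambda/\eps$ arcs which are $\eps$-straight.
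Fix $p\in\R^n$, and put $L=2\log_2(1/\eps)+3$. Each of the distances in
condition (i) makes that condition fail in at most $L$ dyadic intervals of
radii. If (ii) fails for some $r\in[2^j,2^{j+1})$, then the annulus
$\eps2^j<|x-p|<2^{j+1}/\eps$ contributes more than $\eps$ to the integral
\eqref{energy}. No point lies in more than $L$ of these annuli. Hence the
radii which are not $\eps$-conical at $p$ lie in at most
$$J:=\big\lceil L\,(3\Lambda+2\pi)/\eps\big\rceil$$
dyadic intervals. Put $N=c^J$. The statement about densities now follows from
Proposition~\ref{key}(b) and Lemma~\ref{dyadic}.

Choose $\eps$-critical points $y_1,y_2,\dots$ in succession, each one outside
the balls $B_{d(y_i)/10}(y_i)$ about the earlier ones, for as long as
possible. For $i<j$ we have $d(y_i)\leq10\,|y_i-y_j|$, and hence
$d(y_j)\leq11\,|y_i-y_j|$. By Proposition~\ref{key}(a), the radius
$|y_i-y_j|$ is $\eps$-conical neither at $y_i$ nor at $y_j$. By
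Lemma~\ref{dyadic}, the process stops after at most $N$ steps.
\end{proof}

\section{UPPER BOUNDS FOR THE TOPOLOGY}\label{bounds}

We regard $\R^n$ as a subset of $S^n=\R^n\cup\{\infty\}$.

\begin{thm}\label{main}
Given $n\geq3$, $\delta>0$ and $\Lambda<\infty$, there is a constant $C$ with
the following property. Let $\Gamma\subset\R^n$ be a graph with
$\va(\Gamma)\leq4\pi-\delta$ and $\Lambda(\Gamma)\leq\Lambda$, and let $S$ be
the support of a soap film spanning $\Gamma$. Then:
\begin{itemize}
\item[(a)] $S$ is a strong deformation retract of a neighborhood $U$, which
is a compact smooth manifold with boundary.
\item[(b)] The {\em exterior} $E=S^n\setminus{\rm int}\,U$ has a handle
decomposition with at most $C$ handles, and $S^n\setminus S$ is obtained from
$E$ by attaching an open collar.
\item[(c)] The sum of the Betti numbers of $S$, over any field, is at most
$C$.
\item[(d)] At most $C$ points of $S\setminus\Gamma$ have density
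$\geq\frac74$. In particular, the film has at most $C$ tetrahedral points off
the wire.
\end{itemize}
\end{thm}

\begin{proof}
Part (d) is contained in Proposition~\ref{cover}, since the tetrahedral cone
has density $\frac3\pi\arccos(-\frac13)>1.82$. For the rest, we replace $d$
by a Morse function on $\Omega=\R^n\setminus S$. Below, ``bounded'' means
bounded in terms of $n$, $\delta$ and $\Lambda$. Let $D_1,D_2,\dots$ be the
balls of Proposition~\ref{cover}, and let $tD_j$ be the ball concentric with
$D_j$ and $t$ times as large.

{\bf (1)} {\em Smoothing.} Let $\rho$ be a regularized distance
\cite[Ch.~VI, \S2]{St}. This is a smooth function on $\Omega$ with
$d/c\leq\rho\leq d$, $|\nabla\rho|\leq c$ and $|\nabla^2\rho|\leq c/d$, where
$c=c(n)$. Fix a smooth probability density $\phi$ supported in the unit ball.
For $0<\tau\leq\eps/2$, define
$$f(y):=\int d\big(y+\tau\rho(y)z\big)\,\phi(z)\,dz .$$
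Then $|f-d|\leq\tau d\leq d/4$. Changing variables to $y'=y+\tau\rho(y)z$, we
see that $f$ is smooth, with $|\nabla f|+d\,|\nabla^2f|\leq c(n,\tau)$. Also
\begin{equation}\label{grad}
\Big|\nabla f(y)-\int\nabla d(y')\,\phi(z)\,dz\Big|\leq c\,\tau .
\end{equation}

Suppose $y$ is not $\eps$-critical, and let $u$ be a unit vector for which
the definition fails. For almost all $z$ we have $\nabla d(y')=(y'-x)/d(y')$,
where $x$ is the point of $S$ nearest to $y'$. Since
$|y-x|\leq(1+2\tau)d(y)$, we have $\langle u,y-x\rangle>\eps\,d(y)$. Therefore
$\langle u,\nabla d(y')\rangle\geq(\eps-\tau)/(1+\tau)$. By \eqref{grad}, we
may fix $\tau=\tau(n,\eps)$ so small that
$$|\nabla f|\geq\eps/2\quad\mbox{on}\quad\Omega\setminus\textstyle\bigcup_jD_j.$$
Since $S$ is compact, \eqref{grad} also shows, for $\tau$ small, that
$\langle\nabla f(y),y\rangle>0$ whenever $|y|$ is large.

{\bf (2)} {\em Polynomial approximation.} Let $O$ be a connected component of
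$\bigcup_j3D_j$. If two of the balls $3D_j$ meet, the ratio of their radii is
at most $13/7$. Rescale so that one of the balls in $O$ is the unit ball.
Then the diameter of $O$, the radii of its balls and their reciprocals are
all bounded.

Multiply $f$ by a cutoff function which equals $1$ on $O$ and is supported in
the corresponding balls $5D_j\subset\Omega$. We obtain a function of bounded
$C^2$ norm on a closed ball of bounded radius. Such functions form a
precompact set in $C^1$, in which polynomials are dense. So for each $\eta>0$
there is a polynomial $Q$ with $\|Q-f\|_{C^1(O)}<\eta$, whose degree is
bounded in terms of $n$, $\delta$, $\Lambda$ and $\eta$. After adding a small
generic linear function, we may assume that all critical points of $Q$ are
nondegenerate. By B\'ezout's theorem there are at most $(\deg Q)^n$ of them.

Choose a smooth function $\chi:\R^n\to[0,1]$ with bounded gradient, compactly
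supported in $O$, and equal to $1$ on those $D_j$ which lie in $O$. Replace
$f$ on $O$ by $f+\chi\,(Q-f)$. Do this for each component $O$, and undo the
rescalings. If $\eta=\eta(n,\delta,\Lambda)$ is small enough, the resulting
function $F$ satisfies
$$d/2\leq F\leq2d\quad\mbox{on }\Omega,\qquad\qquad
|\nabla F|\geq\eps/4\quad\mbox{on }\Omega\setminus\textstyle\bigcup_jD_j .$$
On each $D_j$ it agrees with one of the rescaled polynomials. Thus
$F:\Omega\to(0,\infty)$ is a proper Morse function with a bounded number of
critical points.

{\bf (3)} {\em Morse theory.} Choose $a>0$ smaller than the infimum of $F$ on
the balls $D_j$, and put $U=S\cup\{F\leq a\}$. On $U\setminus S$, the flow of
$-\nabla F/|\nabla F|^2$ decreases $F$ at unit rate, and has speed at most
$4/\eps$. So the trajectory from $y$ converges to a point of $S$ at time
$F(y)$, and its length is at most $8\,d(y)/\eps$. By these bounds the flow,
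stopped when it reaches $S$, is continuous on $U\times[0,a]$. This proves
(a). The same flow identifies $U\setminus S$ with $\partial U\times(0,a]$.

For large $b$, the set $\{F\geq b\}\cup\{\infty\}$ is a ball, since $F$
increases along rays near infinity. The manifold $E=\{F\geq a\}\cup\{\infty\}$
is obtained from this ball by attaching one handle for each critical point.
This proves (b). Part (c) follows from (a) and (b) by Alexander duality.
\end{proof}

\begin{cor}\label{ntccor}
Let $\Gamma\subset\R^n$ be a graph with $m$ edges. Suppose that
$\nc(\Gamma)\leq4\pi-\delta$, or that $\Gamma$ is piecewise $C^2$ and
$\ctc(\Gamma)\leq4\pi-\delta$. Then the conclusions of Theorem~\ref{main}
hold for every soap film spanning $\Gamma$, with $C=C(n,\delta,m)$.
\end{cor}

\begin{proof}
By Lemma~\ref{visual}(b), Theorem~\ref{main} applies with $\Lambda=m+4\pi$.
\end{proof}

\begin{cor}\label{genus}
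Let $\Gamma\subset\R^n$ be a smooth Jordan curve of total curvature at most
$4\pi-\delta$. Let $M$ be a compact branched minimal surface bounded by
$\Gamma$, orientable or not, with Gauss curvature $K$. Then
$$|\chi(M)|+\int_M|K|\,dA\ \leq\ C(n,\delta).$$
\end{cor}

\begin{proof}
By \cite[Theorem 3.2]{EWW}, $M$ is a smoothly embedded manifold with
boundary. So it is homeomorphic to the support of its varifold, and
Corollary~\ref{ntccor} bounds its Euler characteristic. Since $K\leq0$, the
Gauss--Bonnet formula gives $\int_M|K|\,dA\leq\cC(\Gamma)-2\pi\chi(M)$.
\end{proof}

\begin{cor}\label{limit}
Let $\kappa_g$ be the infimum of the total curvature of smooth Jordan curves
in $\R^3$ which bound a compact orientable branched minimal surface of genus
$g$. Then $\lim_{g\to\infty}\kappa_g=4\pi$.
\end{cor}

\begin{proof}
The curves of \cite{AT} and \cite{Hu} give $\kappa_g\leq4\pi$ for every $g$,
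as is shown in the introduction of \cite{EWW}. Given $\delta>0$,
Corollary~\ref{genus} shows that $\kappa_g\geq4\pi-\delta$ for all large $g$.
\end{proof}

\begin{cor}
Let $\Gamma$ be the $1$-skeleton of a nondegenerate tetrahedron in $\R^3$.
Then the conclusions of Theorem~\ref{main} hold for all soap films spanning
$\Gamma$, with a constant depending only on $\Gamma$.
\end{cor}

\begin{proof}
For a unit vector $u$, let $\sigma_u(e)$ be the sign of $\langle u,e\rangle$.
Then $\frac\pi2-\angle(T,u)=\frac18\int_{S^2}\sigma_T\sigma_u\,dA$. Thus a
vertex with tangent vectors $T_1,T_2,T_3$ contributes to $\ctc$ the amount
$$\max_u\ \frac18\int_{S^2}\sigma_u\sum_i\sigma_{T_i}\,dA\ \leq\
\frac18\int_{S^2}\Big|\sum_i\sigma_{T_i}\Big|\,dA ,$$
and the right side is its contribution to $\nc$. The inequality is strict,
because $\sum_i\sigma_{T_i}$ changes sign across arcs of three different
great circles. For almost all $e$, formula \eqref{mu} gives
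$\mu(e)=\frac32+\frac12$. Hence $\ctc(\Gamma)<\nc(\Gamma)=4\pi$, and
Corollary~\ref{ntccor} applies.
\end{proof}

\begin{obs}
In Theorem~\ref{main} and in Corollaries~\ref{ntccor} and \ref{genus}, the
number $4\pi$ cannot be replaced by a larger one. In Theorem~\ref{main}, the
dependence on $\Lambda$ cannot be dropped.
\end{obs}

Indeed, for any $\eta>0$ and any $g$, there is a smooth Jordan curve in
$\R^3$ of total curvature less than $4\pi+\eta$ which bounds no embedded
surface of genus at most $g$ in its convex hull \cite{AT}, \cite{Hu}. An
area-minimizing integral current bounded by this curve is a smooth embedded
surface \cite{HS}, and it lies in the convex hull. So its genus exceeds $g$.
For the second statement, consider many small flat disks placed far apart.
The visual angle of their boundary is close to $2\pi$.

\section{F\'ARY--MILNOR TYPE THEOREM FOR SOAP FILMS}\label{FM}

A knot is trivial exactly when its exterior is a solid torus. Accordingly, we
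regard a soap film in $\R^3$ as {\em unknotted} when each component of its
exterior is a handlebody. Theorem~\ref{main} provides a compact exterior, and
we now determine it by means of a height function with a single maximum, as
Milnor did for curves. For smooth minimal surfaces, arguments of this kind go
back to Meeks \cite{Me}.

\begin{lem}\label{twopiece}
Let $S$ be the support of a soap film spanning $\Gamma$. Then $S$ lies in the
convex hull of $\,\Gamma$. If $h=\langle e,\cdot\rangle$ has only one local
maximum point on $\Gamma$, then $S\cap\{h>t\}$ is connected for each $t$.
\end{lem}

\begin{proof}
Let $e$ be any unit vector. Suppose that $S'$ is nonempty, open and closed in
$S\cap\{h>t\}$, and disjoint from $\Gamma$. The restriction of the film to
$S'$ is stationary in the half-space $\{h>t\}$, and has bounded support. Let
$\zeta\geq0$ be any smooth nondecreasing function which vanishes near
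$(-\infty,t]$. The vector fields $\zeta(h)\,e$ show that $e$ is normal to the
film almost everywhere on $S'$. The vector fields $\zeta(h)\,x$ then show
that $S'$ has measure zero. This is impossible, as $S'$ is open in the
support.

Applied to half-spaces which miss $\Gamma$, this gives the first statement.
Each component of $\Gamma\cap\{h>t\}$ contains a local maximum point of $h$.
So under the second hypothesis this set is connected, and the second
statement follows as well.
\end{proof}

\begin{thm}\label{unknot}
Let $\Gamma\subset\R^3$ be a connected graph with $m$ edges and no vertex of
degree one, such that $\nc(\Gamma)\leq4\pi-\delta$. Let $S$ be the support of
a soap film spanning $\Gamma$. Then each component of $S^3\setminus S$ is
diffeomorphic to the interior of a handlebody. The number of components and
the sum of their genera are at most $C(\delta,m)$.
\end{thm}

\begin{proof}
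{\bf (1)} {\em The height function.} Gulliver and Yamada proved that the
formula for $\nc$ in section~\ref{defs} remains valid for continuous graphs
of finite net total curvature \cite[\S4]{GY2}. Namely, for almost all $e$ the
height has finitely many local extrema on $\Gamma$, the sum \eqref{mu} is
taken over these and over the vertices, and $\nc(\Gamma)$ is $2\pi$ times the
mean of $\mu$. We may therefore choose such an $e$ with $\mu(e)<2$. Each
local maximum contributes at least $1$ to $\mu(e)$, since there is no vertex
of degree one. So $h=\langle e,\cdot\rangle$ has exactly one local maximum
point $z$ on $\Gamma$. By Lemma~\ref{twopiece}, $S$ is connected, and $z$ is
its only highest point. We use $h$ as the last coordinate of
$\R^3=\R^2\times\R$.

{\bf (2)} {\em A layered neighborhood.} The values of $h$ at local maximum
points of $h|_S$ form a countable set. Choose closely spaced levels
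$t_0<t_1<\dots<t_l$ outside this set, with $t_0<\min_Sh$ and
$t_{l-1}<h(z)<t_l$. For $1\leq j\leq l$, let $P_j$ be the projection to
$\R^2$ of $S\cap\{t_{j-1}\leq h\leq t_j\}$. Let $A_j$ be a small compact
neighborhood of $P_j$ with smooth boundary, each component of which meets
$P_j$. We may assume that $\partial A_j$ is transverse to $\partial A_{j+1}$,
and that $A_l$ is a small disk. Put
$$U'=\bigcup_{j=1}^l A_j\times[t_{j-1},t_j]\ \supset\ S .$$
If these choices are fine enough, $U'$ is disjoint from the exterior $E$ of
Theorem~\ref{main}.

We claim that for $j<l$, every component $A$ of $A_j$ meets $A_{j+1}$. If
not, $S$ misses $A\times\{t_j\}$. Then $S\cap\big(A\times(t_{j-1},t_j]\big)$
is open and closed in $S\cap\{h>t_{j-1}\}$, and does not contain $z$. By
Lemma~\ref{twopiece} it is empty. Since $A$ meets $P_j$, there is a point of
$S$ in $A\times\{t_{j-1}\}$, and this is a local maximum point of $h|_S$.
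This contradicts the choice of $t_{j-1}$.

{\bf (3)} {\em The complement of $U'$.} Put $X=\R^3\setminus U'$ and
$X_j=X\cap\{h<t_j\}$. Set $A_0=A_{l+1}=\emptyset$ and $X_{l+1}=X$. The set
$X_0$ is a half-space. Up to homotopy, $X_{j+1}$ is obtained from $X_j$ by
attaching the surface $\R^2\setminus A_{j+1}$ along its subsurface
$\R^2\setminus(A_j\cup A_{j+1})$. The pieces which are added are the
components of $A_j\setminus A_{j+1}$.

For $j<l$, the claim shows that each piece has part of its boundary on
$\partial A_{j+1}$, where it is not attached. It therefore collapses onto the
union of its attached boundary and a $1$-complex. By induction, $X_l$ has the
homotopy type of a graph. The last step attaches the disk $A_l$. Its boundary
is homotopic in $X_l$ to a large horizontal circle, which can be lowered into
$X_0$ and contracted there. It follows that each component of $X$ has free
fundamental group. The same is then true of $S^3\setminus U'$.

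{\bf (4)} {\em The exterior.} We have
$E\subset S^3\setminus U'\subset S^3\setminus S$, and the composite inclusion
is a homotopy equivalence by Theorem~\ref{main}(b). So the fundamental group
of each component of $E$ injects into a free group, and is itself free.

A smooth $2$-sphere in the interior of $E$ bounds two balls in $S^3$, by
Alexander's theorem. The neighborhood $U$ is connected, so it lies in one of
them, and the other ball lies in $E$. Thus each component of $E$ is
irreducible. A compact connected orientable irreducible $3$-manifold with
nonempty boundary and free fundamental group is a handlebody, possibly a ball
\cite[Ch.~5]{He}. The bounds follow from Theorem~\ref{main}(b) and
Corollary~\ref{ntccor}.
\end{proof}

\end{document}
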